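# The path integral in all dimensions and the universal property of iterated spans

Claude

*Autonomous unpublished manuscript*

**Abstract.** Freed, Hopkins, Lurie and Teleman proposed that finite path integrals assemble into a symmetric monoidal functor $\mathrm{Sum}_n\colon \mathrm{Fam}_n(\mathcal C)\to\mathcal C$ out of the $(\infty,n)$-category of iterated spans with local systems. We construct this functor for every $n$. We prove that $\mathrm{Fam}_n$ is a monad whose algebras are exactly the higher semiadditive $(\infty,n)$-categories. No finiteness or truncation hypothesis is needed on the spaces being summed over. As an application, fully extended topological field theories can be integrated along maps of tangential structures, with Fubini and base change formulas. This gives fully extended Dijkgraaf–Witten theory in every dimension without the cobordism hypothesis.

## 1. Introduction

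"Category" means $\infty$-category and "$n$-category" means $(\infty,n)$-category. We write $\mathcal S$ for spaces and $\iota$ for the space of objects.

Call an essentially small full subcategory $\mathcal K\subset\mathcal S$ *admissible* if it contains the point, is closed under pullbacks, and contains the total space of every fibration whose base and fibres it contains. Examples are the $m$-finite spaces for $-1\le m\le\infty$ (where $m=\infty$ means $\pi$-finite) and the class of all countable homotopy types. Fix an admissible $\mathcal K$.

For an $n$-category $\mathcal C$, Haugseng [Hau18] constructed an $n$-category $\mathrm{Fam}_n(\mathcal C)$. Its objects are families $c\colon X\to\iota\mathcal C$ with $X\in\mathcal K$. Its $k$-morphisms are $k$-fold spans in $\mathcal K$ labelled by $k$-morphisms of $\mathcal C$. In particular $\mathrm{Fam}_n(*)=\mathrm{Span}_n(\mathcal K)$.

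### 1.1 The problem and previous work

Using higher spans takes two steps: one builds a structure in spans, and then one linearizes it. Gödicke, Ho and Stern [GHS] address the first step by describing functors *into* higher spans, with a view to higher Hall algebras and field theories. The second step needs functors *out of* higher spans. Its basic instance is the proposal of [FHLT, §§3, 8]: for suitably linear $\mathcal C$, construct a symmetric monoidal functor
$$\mathrm{Sum}_n\colon\mathrm{Fam}_n(\mathcal C)\to\mathcal C$$
which sends a family of objects to its colimit and a family of $n$-morphisms to its integral. The construction is only sketched there. Later work relies on the sketch or takes it as a hypothesis [FMT, VD].

The best previous results known to me are these.

- Harpaz [Har] solved the case $n=1$ for $m$-finite spaces. He showed that $\mathrm{Fam}_1(\mathcal C)$ is the free $m$-semiadditive category on $\mathcal C$, in the sense of Hopkins and Lurie [HL].
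- For finite groupoids and 2-vector spaces there are bicategorical constructions [Mor, SW].
- Stefanich [Ste] characterized functors out of the variant of higher spans whose top cells are maps. That result has no local systems and requires adjoints in the target.
- Scheimbauer and Walde have announced the extension of Harpaz's universal property to all $n$, for $m$-finite spaces; see the account in [Mas]. I know of no written proof, and nothing below depends on it.

### 1.2 Results

A *$\mathcal K$-monoid* is a presheaf $M$ on $\mathrm{Span}_1(\mathcal K)$ such that $M(X)\to M(*)^X$ is an equivalence for all $X$. It is a space with coherent integration maps $\int_X\colon M(*)^X\to M(*)$. Let $\mathcal V_0$ be the category of $\mathcal K$-monoids.

Inductively, let $\mathcal V_n$ be the full subcategory of $\mathcal V_{n-1}$-enriched categories that have colimits indexed by all spaces in $\mathcal K$. We call its objects *$\mathcal K$-semiadditive $n$-categories*. Thus $n$-morphisms can be integrated, and all lower morphisms can be summed by colimits. Let $U_n\colon\mathcal V_n\to\mathrm{Cat}_n$ be the forgetful functor.

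**Theorem A.** *Let $\mathcal K$ be admissible and $n\ge0$.*

1. *$\mathcal V_n$ is presentably symmetric monoidal, and $U_n$ has a symmetric monoidal left adjoint $F_n$.*
2. *$U_nF_n\simeq\mathrm{Fam}_n$, both as monads and as lax symmetric monoidal functors. So $\mathrm{Fam}_n(\mathcal C)$ is the free $\mathcal K$-semiadditive $n$-category on $\mathcal C$.*
3. *$U_n$ is monadic. So $\mathcal V_n$ is the category of $\mathrm{Fam}_n$-algebras.*
4. *Suppose $\mathcal K$ consists of the $m$-finite spaces and $n\ge1$. Then $U_n$ is a subcategory inclusion, so the space of $\mathrm{Fam}_n$-algebra structures on an $n$-category is empty or contractible. The objects of $\mathcal V_1$ are the $m$-semiadditive categories.*

A $\mathrm{Fam}_n$-algebra structure is a path integral which is normalized on points and satisfies Fubini's theorem coherently. Part (3) says that semiadditivity is necessary as well as sufficient for such an integral to exist.

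**Theorem B.** *Let $\mathcal C$ be a commutative algebra in $\mathcal V_n$. There is a unique map of commutative algebras in $\mathcal V_n$*
$$\mathrm{Sum}_n\colon\mathrm{Fam}_n(\mathcal C)\to\mathcal C$$
*extending the identity of $\mathcal C$. For $n=0$ it is integration. For $n\geq1$ it sends $c\colon X\to\iota\mathcal C$ to an object which is both the colimit and the limit of $c$. On hom-categories it is*
$$\mathrm{Fam}_n(\mathcal C)(c,d)\simeq\lim_{x,y}\mathrm{Fam}_{n-1}\big(\mathcal C(c_x,d_y)\big)\longrightarrow\lim_{x,y}\mathcal C(c_x,d_y)\simeq\mathcal C(\operatorname{colim}c,\lim d),$$
*where the middle map is given by the $\mathrm{Fam}_{n-1}$-algebra structures.*

This is the prescription of [FHLT]. It applies, for example, to every symmetric monoidal $\mathbb Q$-linear $n$-category with $\pi$-finite colimits at all levels (§7.2).

**Theorem C.** *Let $\mathcal C$ be as in Theorem B. Let $Y\xrightarrow{f}X\to BO(n)$ be tangential structures such that the fibres of $f$ lie in $\mathcal K$. There is a map*
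$$f_!\colon\mathrm{Map}^\otimes(\mathrm{Bord}_n^Y,\mathcal C)\to\mathrm{Map}^\otimes(\mathrm{Bord}_n^X,\mathcal C)$$
*which satisfies $(fg)_!\simeq f_!g_!$ and commutes with base change in $X$. Let $M$ be a closed $k$-manifold with $X$-structure, and $\mathcal F(M)$ the space of its lifts to a $Y$-structure. Then*
$$(f_!Z)(M)\simeq\operatorname*{colim}_{\varphi\in\mathcal F(M)}Z(M,\varphi)\quad(k<n),\qquad (f_!Z)(M)\simeq\int_{\varphi\in\mathcal F(M)}Z(M,\varphi)\quad(k=n).$$

For $m$-finite spaces, the freeness statement in A(2) is the kind of result that Scheimbauer and Walde announced, and the priority for that statement is theirs. Besides proving it, this paper goes further in three ways. It treats every admissible class, including untruncated ones, for which the usual inductive construction of norm maps is unavailable. It classifies all coherent path integrals. It also integrates arbitrary fully extended theories. We do not treat sheaf-theoretic linearization over stacks, nor compare our targets with the Morita categories sketched in [FHLT].

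### 1.3 Method

As in [GHS], we begin with maps into spans. We describe them by fibrations rather than subdivisions (§2). The description shows that $\mathrm{Fam}_n$ is *rigid as a functor of its coefficients*: each of its structure maps lies in a contractible component of the space of natural transformations (§3). To identify the abstract free object (§4) with $\mathrm{Fam}_n$, it is then enough to compute objects and hom-categories naturally, and to compare compositions on $\pi_0$ (§5). All higher coherences follow.

## 2. Maps into $\mathrm{Fam}_n$

Put $\boldsymbol\Delta=\Delta^{\times n}$. A map in $\boldsymbol\Delta$ is *active* if each component preserves both endpoints, and *inert* if each component is the inclusion of an interval. Every map factors uniquely as an active map followed by an inert one. Call $\mathbf k\in\boldsymbol\Delta$ *elementary* if $\mathbf k\in\{0,1\}^n$. Let $\mathrm{Int}(\mathbf k)$ be the poset of inert maps into $\mathbf k$. Let $\mathrm{El}(\mathbf k)$ be the weakly contractible subposet of those with elementary source.

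We have full subcategories $\mathrm{Cat}_n\subset\mathrm{Seg}_n\subset\mathrm{PSh}(\boldsymbol\Delta)$ of complete and of arbitrary $n$-fold Segal spaces. On $\mathrm{Seg}_n$, the functor $C\mapsto C_{\mathbf k}$ is corepresented by an object $\theta_{\mathbf k}$ of Joyal's category $\Theta_n$ [Hau18b]. This object is complete and levelwise discrete.

We write $\sum_{x\in X}B_x$ for a colimit over a space. In $\mathrm{Cat}_n$ it is computed levelwise, and it identifies $X$-indexed families with objects over $X$.

**Definition 2.1.** A map $E\to D$ in $\mathrm{PSh}(\boldsymbol\Delta)$ is a *$\mathcal K$-fibration* if its fibres $E_\sigma$, for $\sigma\in D_{\mathbf k}$, satisfy:

- (a) $E_\sigma\in\mathcal K$;
- (b) $E_\sigma\to E_{u^*\sigma}$ is an equivalence for every active $u\colon\mathbf l\to\mathbf k$;
- (c) $E_\sigma\to\lim_{u\in\mathrm{El}(\mathbf k)^{op}}E_{u^*\sigma}$ is an equivalence.

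Condition (b) is the discrete Conduché, or "culf", condition. Conditions (b) and (c) are right orthogonality conditions. Hence $\mathcal K$-fibrations are closed under composition, base change and finite products.

**Lemma 2.2.** *Let $E\to D$ be a $\mathcal K$-fibration. If $D$ lies in $\mathrm{Seg}_n$, or in $\mathrm{Cat}_n$, then so does $E$.*

*Proof.* The Segal condition follows from (c). The constancy conditions follow from (b), because degeneracies are active.

Completeness asks, for certain Segal spaces $D_\bullet$ obtained by fixing all variables but one, that $D_0\to D_1$ be the inclusion of the invertible arrows. By (b), $E_0\to E_1$ is then the inclusion of the arrows with invertible image. These arrows are degenerate, and they include all invertible arrows. ∎

Recall the definition of $\mathrm{Fam}_n(C)$ for $C\in\mathrm{Seg}_n$ [Hau18, §§5–6]. Let $\mathrm{FAM}(C)_{\mathbf k}$ be the space of functors $G\colon\mathrm{Int}(\mathbf k)^{op}\to\mathcal K$ that are right Kan extended from $\mathrm{El}(\mathbf k)^{op}$, together with a map from $G$ to the restriction of $C$. Simplicial operators act through the active–inert factorization. Then $\mathrm{Fam}_n(C)$ is the underlying $n$-fold Segal space of $\mathrm{FAM}(C)$, so the two receive the same maps from any $D\in\mathrm{Seg}_n$. It is complete when $C$ is [Hau18, §§8–9]. (Haugseng treats all spaces; our version is the pullback of his along $\mathrm{Span}_n(\mathcal K)\to\mathrm{Span}_n(\mathcal S)$.)

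**Proposition 2.3.** *Naturally in $C,D\in\mathrm{Seg}_n$, the space $\mathrm{Map}(D,\mathrm{Fam}_nC)$ is the space of spans $D\leftarrow E\to C$ whose left leg is a $\mathcal K$-fibration.*

*Proof.* For any presheaf $D$, let $Q(D)$ be the space of such spans. The conditions in Definition 2.1 can be checked over each multisimplex of $D$. By descent, $Q$ therefore takes colimits to limits. So $Q$ is represented by its restriction to $\boldsymbol\Delta$, and we must identify that restriction with $\mathrm{FAM}(C)$.

An object over the representable presheaf $\mathbf k$ is a presheaf on $\boldsymbol\Delta_{/\mathbf k}$. Factorization gives a left adjoint $r$ to the inclusion $i\colon\mathrm{Int}(\mathbf k)\to\boldsymbol\Delta_{/\mathbf k}$. It is the localization at the active maps, naturally in $\mathbf k$. So the presheaves satisfying (b) are those of the form $r^*G$. Since $r^*$ is left adjoint to $i^*$, a map from $r^*G$ to the restriction of $C$ is the same as a map from $G$ to the restriction of $C$.

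Condition (c) for inert $\sigma$ is the Kan extension condition on $G$. That condition is stable under the simplicial operators, so it gives (c) for every $\sigma$. ∎

Related statements appear in [Lur, §3.2], [HK] and [Ker]. Taking the limit over $n$-cores shows that the $(\infty,\infty)$-category $\mathrm{Span}_\infty(\mathcal K)$ of [GHS] classifies the functors all of whose $n$-cores are $\mathcal K$-fibrations.

Let $\mathcal Q_n$ be the category whose objects are $n$-fold Segal spaces and whose morphisms are the spans of Proposition 2.3 (see [HHLN]). It is symmetric monoidal under the cartesian product. The proposition says that the symmetric monoidal inclusion $\mathrm{Seg}_n\to\mathcal Q_n$ has right adjoint $\mathrm{Fam}_n$. So $\mathrm{Fam}_n$ is a monad and a lax symmetric monoidal functor, and both structures restrict to $\mathrm{Cat}_n$. The structure maps are as follows.

- The unit $\eta$ sends $D\to C$ to $D=D\to C$.
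- The multiplication $\mu$ sends a tower $D\leftarrow E\leftarrow E'\to C$ to $D\leftarrow E'\to C$.
- The map $\lambda\colon\mathrm{Fam}_nC\times\mathrm{Fam}_nC'\to\mathrm{Fam}_n(C\times C')$ sends $(E,E')$ to $E\times_DE'$.

Both $\eta$ and $\mu$ are symmetric monoidal transformations. For symmetric monoidal $\mathcal C$, we obtain on $\mathrm{Fam}_n(\mathcal C)$ the tensor product of [FHLT]: multiply the spaces and tensor the labels.

Write $TS=\mathrm{Fam}_0(S)=\sum_{X\in\iota\mathcal K}\mathrm{Map}(X,S)$. For families $c\colon X\to\iota\mathcal C$ and $d\colon Y\to\iota\mathcal C$, put
$$\langle c,d\rangle=\sum_{(x,y)\in X\times Y}\mathcal C(c_x,d_y)\in\mathrm{Cat}_{n-1}.$$

**Lemma 2.4.** *Let $\mathcal C\in\mathrm{Cat}_n$, with $n\ge1$ in (1) and (2).*

1. *The space of objects of $\mathrm{Fam}_n\mathcal C$ is $T(\iota\mathcal C)$. Naturally in $(\mathcal C,c,d)$, we have $\mathrm{Fam}_n(\mathcal C)(c,d)\simeq\mathrm{Fam}_{n-1}\langle c,d\rangle$.*
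2. *The composite of $D\leftarrow W\to\langle c,d\rangle$ and $D'\leftarrow W'\to\langle d,e\rangle$ is $D\times D'\leftarrow W\times_YW'\to\langle c,e\rangle$, with labels composed in $\mathcal C$. The identity of $c$ is $*\leftarrow X\to\langle c,c\rangle$.*
3. *For $X\in\mathcal K$, taking fibres over $X$ gives $\mathrm{Fam}_n(\sum_xB_x)\simeq\lim_x\mathrm{Fam}_n(B_x)$.*

*Proof.* (1) A $\mathcal K$-fibration over a point is a space in $\mathcal K$. This gives the objects.

Let $[1](D)$ be the $n$-category with objects $0,1$ and one nontrivial hom-category $D$. As a presheaf it is $\Delta^1\boxtimes D$ with each end collapsed to a point. Apply the argument of Proposition 2.3 in the first variable. It identifies $Q(\Delta^1\boxtimes D)$ with the space of diagrams $W_0\leftarrow W\to W_1$ of $\mathcal K$-fibrations over $D$, equipped with a map to $\mathcal C_0\leftarrow\mathcal C_1\to\mathcal C_0$. Prescribing the endpoints $c,d$ fixes $W_0=D\times X$ and $W_1=D\times Y$ with their labels. What remains is a span $D\leftarrow W\to\langle c,d\rangle$.

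(2) The two spans classify a fibration $E$ over the $n$-category with objects $0,1,2$ and hom-categories $D$, $D'$, $D\times D'$. The part of $E_2$ over $(0,1,2)$ is $W\times_YW'$ by the Segal condition. By (b), composition identifies it with the part of $E_1$ over $(0,2)$. For identities, apply (b) to $[1]\to[0]$.

(3) Given $W\to D\times X$, we claim that $W\to D$ is a $\mathcal K$-fibration if and only if every $W_x\to D$ is. For (a) this is admissibility. Conditions (b) and (c) can be checked fibrewise over $X$, because $\mathrm{El}(\mathbf k)$ is weakly contractible. ∎

## 3. Rigidity

We use the following fact repeatedly.

$(*)$ *In a diagram of spaces, choose a contractible component of each space, compatibly with the maps. The limit of these components is a contractible component of the limit.*

Call a functor $G\colon\mathcal A\to\mathcal S$ *familial* if $G\simeq\operatorname{colim}_{b\in B}\mathrm{Map}(A_b,-)$ for a space $B$. The elements $g_b\in G(A_b)$ given by the identity maps are *generic*. By Yoneda, $\mathrm{Nat}(G,H)\simeq\lim_bH(A_b)$.

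Call $\alpha\colon G\to H$ *rigid* if each $\alpha(g_b)$ lies in a contractible component of $H(A_b)$. By $(*)$, the component of a rigid $\alpha$ is contractible. It consists of all transformations that agree with $\alpha$ *on $\pi_0$*, meaning that they induce the same maps $\pi_0G(A)\to\pi_0H(A)$ for all $A$.

**Lemma 3.1.** *Let $G,H\colon I\to\mathrm{Fun}(\mathcal A,\mathcal S)$ be diagrams with every $G_i$ familial, and let $\alpha_i\colon G_i\to H_i$ be given. Suppose that, for every $u\colon i\to j$, the map $H(u)\alpha_i$ is rigid and agrees with $\alpha_jG(u)$ on $\pi_0$. Then the space of transformations $G\to H$ that agree with every $\alpha_i$ on $\pi_0$ is contractible.*

*Proof.* The space $\mathrm{Nat}(G,H)$ is the limit of the spaces $\mathrm{Nat}(G_i,H_j)$ over the twisted arrow category of $I$. At $u\colon i\to j$, choose the component of $H(u)\alpha_i$. It is contractible, and membership in it is detected on $\pi_0$. So the choices are compatible, and $(*)$ applies. ∎

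For $r\ge0$ and $a_1,\dots,a_r\ge0$, the maps $\eta,\mu,\lambda$ combine to a transformation of functors $(\mathrm{Cat}_n)^r\to\mathrm{Cat}_n$,
$$\kappa\colon\mathrm{Fam}_n^{a_1}(\mathcal C_1)\times\dots\times\mathrm{Fam}_n^{a_r}(\mathcal C_r)\longrightarrow\mathrm{Fam}_n(\mathcal C_1\times\dots\times\mathcal C_r).$$
Here the exponents denote iteration.

**Proposition 3.2 (Rigidity).**

1. *Let $H\colon\mathrm{Cat}_n\to\mathrm{PSh}(\boldsymbol\Delta)$ be a functor. Suppose given, for each $\mathbf k$, a natural equivalence $\mathrm{Fam}_n(-)_{\mathbf k}\simeq H(-)_{\mathbf k}$. If these commute with the simplicial operators on $\pi_0$, they assemble to an equivalence $\mathrm{Fam}_n\simeq H$.*
2. *Each $\kappa$ lies in a contractible component of the space of natural transformations. That component contains every transformation which agrees with $\kappa$ on $\pi_0$ in elementary degrees.*

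*Proof.* Call a span $D\leftarrow W\to C$ *monic* if $W\to D\times C$ is a monomorphism. A subobject has a contractible space of automorphisms. So a monic span lies in a contractible component of $\mathrm{Map}(D,\mathrm{Fam}_nC)$.

By Proposition 2.3 and Lemma 2.2, the source of $\kappa$ is familial in each degree $\mathbf k$. A generic element consists of $r$ towers of $\mathcal K$-fibrations over $\theta=\theta_{\mathbf k}$, of heights $a_1,\dots,a_r$, with $\mathcal C_i$ equal to the top $E_i$ of the $i$-th tower. Apply $\kappa$ and then an operator $\theta'\to\theta$. The result is the span
$$\theta'\longleftarrow\theta'\times_\theta E_1\times_\theta\dots\times_\theta E_r\longrightarrow E_1\times\dots\times E_r .$$
This span is monic, because $\theta$ is levelwise discrete. Thus $\kappa$ followed by any operator is rigid.

The case $r=a_1=1$ says that the operators of $\mathrm{Fam}_n$ are rigid. So (1) follows from Lemma 3.1. The same lemma shows that the transformations agreeing with $\kappa$ on $\pi_0$ in all degrees form a contractible space.

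Finally, suppose $\beta$ agrees with $\kappa$ on $\pi_0$ in elementary degrees. Let $g$ be generic of degree $\mathbf k$. For each $u\in\mathrm{El}(\mathbf k)$, the points $u^*\beta(g)$ and $u^*\kappa(g)$ lie in the same contractible component. By the Segal condition and $(*)$, the points $\beta(g)$ and $\kappa(g)$ lie in the same component. So $\beta$ agrees with $\kappa$ on $\pi_0$ in all degrees. ∎

**Lemma 3.3.** *Let $A,B$ be associative algebras in a monoidal category, or commutative algebras in an $\infty$-operad. Let $f\colon A\to B$ be unital and multiplicative up to homotopy. Suppose that, for all $r\ge0$, the composite $A^{\otimes r}\to A\to B$ lies in a contractible component of its mapping space. Then the space of algebra maps whose underlying map is homotopic to $f$ is contractible.*

*Proof.* Using the monoidal envelope and the Yoneda embedding, we may assume that the ambient category is presentably (symmetric) monoidal, in a larger universe. Let $S$ be the free algebra monad. The space of algebra maps is $\mathrm{Tot}\,\mathrm{Map}(S^\bullet A,B)$.

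Each $S^kA$ is a colimit of tensor powers of $A$, indexed by a groupoid. By $(*)$, the component of $S^kA\to A\to B$ is contractible, and membership in it can be tested on those tensor powers. Since $f$ is unital and multiplicative up to homotopy, these components form a cosimplicial subspace. Its totalization is contractible, and it is the space in question. ∎

## 4. Semiadditive $n$-categories

### 4.1 Enriched categories

Let $\mathcal V$ be presentably symmetric monoidal. We use the following standard results.

**(E1)** [GH] Let $\mathrm{Cat}^{\mathrm{fl}}[\mathcal V]$ be the category of flagged $\mathcal V$-categories, called categorical algebras there. The space of objects gives a cartesian and cocartesian fibration to $\mathcal S$. Its fibres are categories of algebras in $\mathcal V$ over planar operads, and in them sifted colimits are computed on hom-objects.

The complete objects form a presentably symmetric monoidal localization $\mathrm{Cat}[\mathcal V]$. Its equivalences are the fully faithful, essentially surjective functors, and its tensor product is given on hom-objects by that of $\mathcal V$. A symmetric monoidal left adjoint $F\dashv U$ induces a symmetric monoidal left adjoint $F_*\dashv U_*$, by applying $F$ and $U$ to hom-objects and completing if necessary.

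**(E2)** [Hin, Hei] A presentable $\mathcal V$-module is a large $\mathcal V$-category. Call an object $a$ of it *atomic* if $\mathrm{Hom}(a,-)$ preserves colimits and $\mathcal V$-tensors. Each $\mathcal A\in\mathrm{Cat}[\mathcal V]$ has a fully faithful Yoneda embedding $y\colon\mathcal A\to\mathcal P(\mathcal A)$ into a presentable $\mathcal V$-module. The representables are atomic and generate under colimits and tensors. For a presentable module $\mathcal N$, the $\mathcal V$-linear left adjoints $\mathcal P(\mathcal A)\to\mathcal N$ are the same as $\mathcal V$-functors $\mathcal A\to\mathcal N$. It follows that $\mathcal P(\mathcal A)\simeq\mathcal N$ whenever $\mathcal A$ is a full subcategory of atomic generators of $\mathcal N$.

**(E3)** [Hau15] We have $\mathrm{Cat}[\mathrm{Cat}_{n-1}]\simeq\mathrm{Cat}_n$. Flagged $\mathrm{Cat}_{n-1}$-categories are the Segal objects in $\mathrm{Cat}_{n-1}$ whose zeroth term is a space.

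Call $\mathcal V$ *ambidextrous* if, for every $X\in\mathcal K$, the functor $\lim_X\colon\mathcal V^X\to\mathcal V$ preserves colimits and $\mathcal V$-tensors. Put $\Gamma=\mathrm{Map}(1,-)$.

**Lemma 4.1.** *Suppose there is a natural transformation $\int\colon T\Gamma\to\Gamma$ which is unital and associative up to homotopy, with respect to the monad $T$. Then $\mathcal V$ is ambidextrous.*

*Proof.* Let $w\in\mathcal V^X$ be constant at $1$, so that $\lim_X=\mathrm{Hom}(w,-)$. Write $X(x,x')\in\mathcal K$ for the path space and $1[S]=\operatorname{colim}_S1$. The object $h_x=1[X(x,-)]$ corepresents evaluation at $x$. Put
$$G(v)=\operatorname*{colim}_{x\in X}\ \mathrm{Hom}(w,h_x)\otimes v_x .$$
This functor preserves colimits and tensors. Composition gives a $\mathcal V$-natural map $\rho\colon G\to\mathrm{Hom}(w,-)$.

It suffices to find $t\in\Gamma G(w)$ with $\rho(t)\simeq\mathrm{id}_w$. Indeed, by Yoneda, $t$ then defines a $\mathcal V$-natural section of $\rho$, and $\lim_X$ is a retract of $G$.

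A path $\gamma\in X(x,x')$ gives a point $[\gamma]\in\Gamma 1[X(x,x')]$. Define
$$t_x=\Big(x'\mapsto\int_{\gamma\in X(x,x')}[\gamma]\Big)\in\Gamma\mathrm{Hom}(w,h_x),\qquad t=\int_{x\in X}t_x\in\Gamma G(w).$$
By naturality of $\int$, the element $\rho(t)\in\Gamma(1)^X$ is the function
$$x'\longmapsto\int_{x\in X}\int_{\gamma\in X(x,x')}1\ \simeq\int_{\sum_xX(x,x')}1 .$$
The spaces $\sum_xX(x,x')$ are contractible. So this function is constant at $1$, which means that it is $\mathrm{id}_w$. ∎

A *sum* in $\mathcal A\in\mathrm{Cat}[\mathcal V]$ is a cocone $(a_x\to s)_{x\in X}$, with $X\in\mathcal K$, such that $\mathcal A(s,b)\to\lim_x\mathcal A(a_x,b)$ is an equivalence for all $b$. Let $\mathrm{Cat}^\oplus[\mathcal V]\subset\mathrm{Cat}[\mathcal V]$ be the full subcategory of those $\mathcal A$ in which every family indexed by a space in $\mathcal K$ has a sum.

**Lemma 4.2.** *Let $\mathcal V$ be ambidextrous. A cocone is a sum if and only if $\operatorname{colim}_xy(a_x)\to y(s)$ is an equivalence. Hence a sum satisfies $\mathcal A(b,s)\simeq\operatorname{colim}_x\mathcal A(b,a_x)$, and every $\mathcal V$-functor preserves sums.*

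*Proof.* The "if" direction is the Yoneda lemma. Conversely, $z=\operatorname{colim}_xy(a_x)$ is atomic, because $\mathrm{Hom}(z,-)=\lim_x\mathrm{Hom}(y(a_x),-)$. If the cocone is a sum, then $\mathrm{Hom}(y(s),-)\to\mathrm{Hom}(z,-)$ is an equivalence on representables. Both sides preserve colimits and tensors, so it is an equivalence everywhere, and $z\simeq y(s)$.

For the last claim, extend the functor to a left adjoint between presheaf categories. ∎

Let $\widehat{\mathcal A}\subset\mathcal P(\mathcal A)$ be the closure of the representables under colimits indexed by spaces in $\mathcal K$. It is small and has all sums.

**Proposition 4.3.** *Let $\mathcal V$ be ambidextrous. Then $\mathcal A\mapsto\widehat{\mathcal A}$ is an accessible symmetric monoidal localization of $\mathrm{Cat}[\mathcal V]$ onto $\mathrm{Cat}^\oplus[\mathcal V]$. The category $\mathrm{Cat}^\oplus[\mathcal V]$ is again ambidextrous.*

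*Proof.* Call $i\colon\mathcal A\to\mathcal A'$ a *sum-extension* if it is fully faithful and every object of $\mathcal A'$ is an iterated sum of objects of $\mathcal A$. In that case $\mathcal P(\mathcal A)\simeq\mathcal P(\mathcal A')$, by Lemma 4.2 and (E2). So $\mathrm{Map}(\mathcal A',\mathcal P\mathcal B)\simeq\mathrm{Map}(\mathcal A,\mathcal P\mathcal B)$ for every $\mathcal B$.

Suppose $\mathcal B$ has all sums. By Lemma 4.2, a functor $\mathcal A'\to\mathcal P\mathcal B$ lands in $\mathcal B$ as soon as its restriction to $\mathcal A$ does. Thus $\mathcal B$ is local for all sum-extensions. Since $\mathcal A\to\widehat{\mathcal A}$ is one, it is a reflection.

The localization is accessible. Indeed, $\mathcal B$ has all sums as soon as it is local for the maps $\mathcal A\to\widehat{\mathcal A}$ with $\mathcal A$ free on a space in $\mathcal K$.

If $i$ is a sum-extension, so is $i\otimes\mathcal B$ for any $\mathcal B$, because each functor $(-,b)\colon\mathcal A'\to\mathcal A'\otimes\mathcal B$ preserves sums. So the localization is symmetric monoidal [HA, 2.2.1.9].

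On $\mathrm{Cat}^\oplus[\mathcal V]$ we have $\Gamma\mathcal A=\iota\mathcal A$. The space of sum cocones is functorial in $\mathcal A$, by Lemma 4.2, and projects to $T\iota\mathcal A$ by an equivalence. Taking the vertex gives a natural map $T\iota\mathcal A\to\iota\mathcal A$. It is unital and associative, since an iterated sum is a sum over the total space. Now apply Lemma 4.1. ∎

Compare the categorical ambidexterity of [Har, BM] and the iterated completions of [GJF].

### 4.2 The base of the induction

The category $\mathcal V_0$ is the localization of $\mathrm{PSh}(\mathrm{Span}_1\mathcal K)$ at the maps $\operatorname{colim}_Xy(*)\to y(X)$. Tensoring such a map with $y(Y)$ gives the local equivalence $\operatorname{colim}_Xy(Y)\to y(X\times Y)$. So Day convolution makes $\mathcal V_0$ presentably symmetric monoidal. The functor $U_0M=M(*)=\Gamma M$ is conservative, and it is right adjoint to the unit functor $F_0\colon\mathcal S\to\mathcal V_0$.

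**Lemma 4.4.** *There is an equivalence $U_0F_0\simeq T$ compatible with $\eta,\mu,\lambda$.*

*Proof.* Let $j\colon\mathcal K\to\mathrm{Span}_1\mathcal K$ be the inclusion. For a space $S$, let $h_S=\mathrm{Map}(-,S)\in\mathrm{PSh}(\mathcal K)$. Since $*\in\mathcal K$, the functor $S\mapsto h_S$ is fully faithful. A presheaf $M$ is a $\mathcal K$-monoid exactly when $j^*M\simeq h_{M(*)}$. We compute
$$(j_!h_S)(X)\simeq\operatorname*{colim}_{Y\in\mathcal K_{/S}}\ \sum_{A\in\iota(\mathcal K_{/X})}\mathrm{Map}(A,Y)\simeq\sum_{A\in\iota(\mathcal K_{/X})}\mathrm{Map}(A,S)=\mathrm{Map}_{\mathcal Q_0}(X,S)\simeq(TS)^X.$$
So $j_!h_S$ is a $\mathcal K$-monoid, and by adjunction it is $F_0S$.

The category $\mathrm{Span}_1\mathcal K$ is a full symmetric monoidal subcategory of $\mathcal Q_0$. The restricted Yoneda functor $\mathcal Q_0\to\mathcal V_0$ is lax symmetric monoidal, and by the computation it extends $F_0$. It is fully faithful, since $\mathrm{Map}(F_0S,F_0S')\simeq\mathrm{Map}(S,TS')$.

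Its structure maps $F_0S\otimes F_0S'\to F_0(S\times S')$ are equivalences when $S$ and $S'$ are points. Both sides preserve colimits in each variable, so they are always equivalences. Thus $\mathcal Q_0$ is equivalent to the category of free objects of $\mathcal V_0$, as a symmetric monoidal category under $\mathcal S$. The lemma follows. ∎

**Proof of Theorem A(1).** By Lemmas 4.4 and 4.1, $\mathcal V_0$ is ambidextrous. By Proposition 4.3 and induction, $\mathcal V_n=\mathrm{Cat}^\oplus[\mathcal V_{n-1}]$ is presentably symmetric monoidal and ambidextrous. The functor $U_n$ is the restriction of $(U_{n-1})_*$. Its left adjoint is the symmetric monoidal functor $F_n\mathcal C=\widehat{(F_{n-1})_*\mathcal C}$. ∎

By induction, $U_n$ is conservative. In particular, whether a cocone is a sum can be tested in the underlying $n$-category.

## 5. Identification of the free objects

Put $P_n=U_nF_n$. Like $\mathrm{Fam}_n$, it has structure maps $\eta,\mu,\lambda$.

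**Proposition 5.1.** *There is a natural equivalence $P_n\simeq\mathrm{Fam}_n$ under which $\eta$, $\mu$ and $\lambda$ correspond, up to homotopies of natural transformations.*

*Proof.* The case $n=0$ is Lemma 4.4. Let $n\ge1$, and write $F\dashv U$ for $F_{n-1}\dashv U_{n-1}$.

By induction, maps $FD\to FC$ in $\mathcal V_{n-1}$ correspond to spans $D\leftarrow W\to C$. The map $Ff$ corresponds to $D=D\xrightarrow{f}C$. Composition corresponds to composition of spans, and tensor product to product of spans. This holds because these operations are expressed through $\eta,\mu,\lambda$ by the same formulas on both sides. By naturality it also holds in families indexed by a space.

**Step 1: objects and hom-categories.** Let $\mathcal B=F_n\mathcal C$. It is generated under sums by the objects of $\mathcal C$, and for two such objects $\mathcal B(a,b)=F\mathcal C(a,b)$. Taking sums gives a natural map
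$$s\colon T(\iota\mathcal C)\to\iota\mathcal B.$$
Let $H\mathcal C$ be the flagged $\mathrm{Cat}_{n-1}$-category obtained by restricting $P_n\mathcal C$ along $s$. Its space of objects is $T(\iota\mathcal C)$, and it has a natural fully faithful map to $P_n\mathcal C$.

By the definition of sums and Lemma 4.2,
$$\mathcal B(sc,sd)\simeq\lim_x\mathcal B(c_x,sd)\simeq\lim_x\operatorname*{colim}_yF\mathcal C(c_x,d_y)\simeq\lim_xF\langle c_x,d\rangle .$$
Apply $U$, the inductive hypothesis and Lemma 2.4. This gives
$$H\mathcal C(c,d)\simeq\lim_x\mathrm{Fam}_{n-1}\langle c_x,d\rangle\simeq\mathrm{Fam}_{n-1}\langle c,d\rangle\simeq\mathrm{Fam}_n(\mathcal C)(c,d).\tag{5.1}$$
These equivalences are natural in $(\mathcal C,c,d)$, because sum cocones are unique and are preserved by all enriched functors. So we have a natural equivalence between the underlying graphs of $H\mathcal C$ and $\mathrm{Fam}_n\mathcal C$.

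Explicitly, a functor $\alpha\colon D\to H\mathcal C(c,d)$ is a family of maps $\alpha_x\colon FD\to F\langle c_x,d\rangle$. These are spans $D\leftarrow W_x\to\langle c_x,d\rangle$, and (5.1) sends $\alpha$ to the span with apex $W=\sum_xW_x$.

**Step 2: composition.** Let $\beta\colon D'\to H\mathcal C(d,e)$ have components $\beta_y$ and apex $W'$. By associativity of composition in $\mathcal B$, the component $(\beta\alpha)_x$ is the composite
$$FD\otimes FD'\xrightarrow{\alpha_x\otimes1}\operatorname*{colim}_yF\mathcal C(c_x,d_y)\otimes FD'\xrightarrow{\operatorname{colim}_y1\otimes\beta_y}\operatorname*{colim}_yF\mathcal C(c_x,d_y)\otimes F\langle d_y,e\rangle\to F\langle c_x,e\rangle .$$
The last map is $F$ applied to composition in $\mathcal C$. The first two maps correspond to spans with apexes $W_x\times D'$ and $\sum_y\mathcal C(c_x,d_y)\times W'_y$. Their fibre product over $\langle c_x,d\rangle\times D'$ is $W_x\times_YW'$. Hence $\beta\alpha$ corresponds to
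$$D\times D'\leftarrow W\times_YW'\to\langle c,e\rangle,$$
as in Lemma 2.4(2).

The $x$-component of the identity of $sc$ is the coprojection $c_x\to sc$. This is $F$ applied to the point $(x,\mathrm{id})$ of $\langle c_x,c\rangle$. So the identity corresponds to $*\leftarrow X\to\langle c,c\rangle$.

**Step 3: coherence.** By the Segal condition, the equivalence of graphs gives equivalences of $(n-1)$-categories $(H\mathcal C)_k\simeq(\mathrm{Fam}_n\mathcal C)_k$, natural in $\mathcal C$. They commute with the operators in the last $n-1$ variables. In the first variable, an operator acts on a composable string by deleting outer terms, composing, and inserting identities. By Step 2, the equivalences commute with these operators on $\pi_0$.

Proposition 3.2(1) now gives $H\simeq\mathrm{Fam}_n$. This equivalence restricts to (5.1) on graphs, by the uniqueness in Lemma 3.1 applied to the subcategory $\{[0]\rightrightarrows[1]\}\times\Delta^{\times(n-1)}$ of $\boldsymbol\Delta$.

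**Step 4: $H=P_n$.** Since $\mathrm{Fam}_n\mathcal C$ is complete, so is $H\mathcal C$. Hence $H\mathcal C$ is a full subcategory of $P_n\mathcal C$, and $s$ is a monomorphism.

So a family of objects in the image of $s$, indexed by $I\in\mathcal K$, lifts to a family of families $c^i\colon X_i\to\iota\mathcal C$. Its sum is $sc$, where $c$ is the total family on $\sum_iX_i\in\mathcal K$. Thus the image of $s$ is closed under sums. It contains the generators, so it is everything. We conclude that $P_n\simeq H\simeq\mathrm{Fam}_n$.

**Step 5: the structure maps.** By Proposition 3.2(2), it suffices to compare each structure map up to homotopy on individual objects and on individual functors from some $D$ to a hom-category.

The unit of $P_n$ sends an object to a one-point family. On hom-categories it is the unit of $P_{n-1}$. So it agrees with the unit of $\mathrm{Fam}_n$.

The map $\lambda$ is induced by $F_n\mathcal C\otimes F_n\mathcal C'\to F_n(\mathcal C\times\mathcal C')$. This preserves sums in each variable, so it sends $(sc,sc')$ to $s(c\times c')$. On hom-objects between generators it is the monoidal structure map of $F$. It therefore sends $(\alpha,\alpha')$ to the family $(\alpha_x\otimes\alpha'_{x'})$. The apex of this family is $W\times W'$, as required.

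The map $\mu$ underlies the counit $\varepsilon\colon F_n\mathcal D\to F_n\mathcal C$, where $\mathcal D=P_n\mathcal C\simeq\mathrm{Fam}_n\mathcal C$. Since $\varepsilon$ preserves sums, it sends a family of families $\mathbf c=(c^i)_{i\in I}$ to the total family $c$. Let $\mathbf d=(d^j)_{j\in J}$ be a second object, with total family $d$. Let $\alpha\colon D\to P_n\mathcal D(\mathbf c,\mathbf d)$ have components $\alpha_i$ and apex $W$.

On hom-objects between generators, $\varepsilon$ is the counit of $F\dashv U$. So the component of $\varepsilon\alpha$ at $(i,x)$ is
$$FD\xrightarrow{\alpha_i}\operatorname*{colim}_jF\mathcal D(c^i,d^j)\xrightarrow{\operatorname{colim}_j\tau^{ij}_x}\operatorname*{colim}_jF\langle c^i_x,d^j\rangle=F\langle c^i_x,d\rangle,$$
where the $\tau^{ij}_x$ are the components of the identity functor of $\mathcal D(c^i,d^j)$. That identity functor corresponds to the universal span $\mathcal D(c^i,d^j)\leftarrow V^{ij}\to\langle c^i,d^j\rangle$. Hence $\varepsilon\alpha$ corresponds to
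$$D\longleftarrow W\times_{\langle\mathbf c,\mathbf d\rangle}\sum_{i,j}V^{ij}\longrightarrow\langle c,d\rangle .\tag{5.2}$$
On the side of $\mathrm{Fam}_n$, the functor $\alpha$ is a tower $[1](D)\leftarrow E\leftarrow E'\to\mathcal C$. Here $E'$ is the pullback of the universal fibration along $E\to\mathcal D$. The part of $E'_1$ over $W\subset E_1$ is therefore the apex of (5.2). So the multiplication of $\mathrm{Fam}_n$ also sends $\alpha$ to (5.2). ∎

**Proof of Theorem A(2).** Monads are associative algebras in $\mathrm{End}(\mathrm{Cat}_n)$. Lax symmetric monoidal functors are commutative algebras in the Day convolution operad [HA, §2.2.6]. The operations of that operad are the natural maps $\prod_iG_i(\mathcal C_i)\to G(\prod_i\mathcal C_i)$.

Apply Lemma 3.3, in both settings, to the equivalence $\mathrm{Fam}_n\to P_n$ of Proposition 5.1. The composites that occur there are instances of $\kappa$ followed by this equivalence. They lie in contractible components by Proposition 3.2(2). ∎

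**Remark 5.2.** The same argument applies to the maps $\mathrm{id}\to P_n$ and $\mathrm{Fam}_n^2\to P_n$, taking all $a_i=0$ and all $a_i=2$ respectively. So the equivalence also identifies $\eta$ and $\mu$ as *symmetric monoidal* transformations.

## 6. The converse and uniqueness

**Proof of Theorem A(3).** The functor $U_n$ is a conservative right adjoint. By the Barr–Beck–Lurie theorem [HA, 4.7.3.5], it remains to show that it preserves colimits of $U_n$-split simplicial objects.

Let $n=0$. If $M_\bullet(*)$ is split, then its colimit is preserved by $(-)^X$. So the pointwise colimit of $M_\bullet$ is a $\mathcal K$-monoid, as required.

Now assume that $U=U_{n-1}$ is monadic. We first show that
$$U_*\colon\mathrm{Cat}^{\mathrm{fl}}[\mathcal V_{n-1}]\to\mathrm{Cat}^{\mathrm{fl}}[\mathrm{Cat}_{n-1}]$$
is monadic. It is conservative. So it suffices that it preserve the colimit of the bar construction $F_*(U_*F_*)^\bullet A$, for every $U_*F_*$-algebra $A$. The unit of this monad is an equivalence on spaces of objects. Hence so are the multiplication and the action on $A$. The bar construction, and the splitting of its image under $U_*$, therefore have a constant space of objects. By (E1) the colimit is computed on hom-objects. There it is $U$-split, so $U$ preserves it.

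Let $\mathcal A_\bullet$ be a $U_n$-split simplicial object of $\mathcal V_n$, and let $\mathcal A$ be its colimit in flagged $\mathcal V_{n-1}$-categories. Since $U_*$ is monadic, $U_*\mathcal A$ is the split colimit of $U_n\mathcal A_\bullet$. In particular $\mathcal A$ is complete, and the enriched functor $q\colon\mathcal A_0\to\mathcal A$ has a section on spaces of objects.

Every family in $\mathcal A$ thus lifts to $\mathcal A_0$, where it has a sum. By Lemma 4.2, $q$ preserves that sum. So $\mathcal A$ lies in $\mathcal V_n$. It is the colimit of $\mathcal A_\bullet$ there, and $U_n$ preserves it. ∎

**Proof of Theorem A(4).** Here $\mathcal V_0$ is the category of $m$-commutative monoids. We use two results of [Har, §5]; see [CSY21] for $m=\infty$.

- Presentable $\mathcal V_0$-modules form a full subcategory of $\mathrm{Pr}^L$, consisting of the $m$-semiadditive presentable categories.
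- On an $m$-semiadditive category, a functor to $\mathcal S$ that preserves $m$-finite limits lifts uniquely to such a functor to $\mathcal V_0$.

Let $\mathcal B\in\mathcal V_1$. It is closed under $m$-finite colimits in the $m$-semiadditive category $\mathcal P(\mathcal B)$, so it is $m$-semiadditive. By Lemma 4.2, $U_1$ gives a conservative functor $R$ to the category of small $m$-semiadditive categories and functors preserving $m$-finite colimits.

Conversely, let $\mathcal C$ be $m$-semiadditive. Let $\mathcal N$ be the category of presheaves on $\mathcal C$ that preserve $m$-finite limits. We may regard $\mathcal N$ as a full subcategory of $\mathrm{Fun}(\mathcal C^{op},\mathcal V_0)$. It is closed under colimits and tensors there, because $\mathcal V_0$ is ambidextrous.

By uniqueness of lifts, $\mathrm{Hom}(y(c),-)$ is evaluation at $c$. So it preserves colimits. It also preserves tensors, because the unit generates $\mathcal V_0$ under colimits. Thus the representables form an object $\underline{\mathcal C}\in\mathcal V_1$ with $\mathcal P(\underline{\mathcal C})\simeq\mathcal N$.

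It follows that enriched functors $\underline{\mathcal C}\to\mathcal P(\mathcal B)$ are the same as left adjoints $\mathcal N\to\mathcal P(\mathcal B)$. These in turn are the same as functors $\mathcal C\to\mathcal P(\mathcal B)$ preserving $m$-finite colimits. Restricting to the functors that land in $\mathcal B$ shows that $\mathcal C\mapsto\underline{\mathcal C}$ is left adjoint to $R$, with invertible unit. Since $R$ is conservative, it is an equivalence. This settles $n=1$.

Suppose $U_n$ is a monomorphism of categories. It is then faithful, so its counits are epimorphisms, and so are their tensor products. Therefore
$$\mathrm{Map}(\mathcal A_1\otimes\dots\otimes\mathcal A_r,\mathcal B)\to\mathrm{Map}(U_n\mathcal A_1\times\dots\times U_n\mathcal A_r,U_n\mathcal B)$$
is a monomorphism. So $U_n$ is a monomorphism of operads. It induces monomorphisms on categories of operad algebras, and hence, by (E1), on enriched categories. Thus $U_{n+1}$ is a monomorphism. The statement about algebra structures follows from A(3). ∎

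## 7. The path integral and field theories

### 7.1 Proofs of Theorems B and C

**Proof of Theorem B.** The adjunction $F_n\dashv U_n$ lifts to commutative algebras. Its counit at $\mathcal C$ is the unique algebra map $F_nU_n\mathcal C\to\mathcal C$ extending the identity. By A(2) and Remark 5.2, its source is $\mathrm{Fam}_n(\mathcal C)$ with the usual symmetric monoidal structure and the usual inclusion of $\mathcal C$. Define $\mathrm{Sum}_n$ to be this counit. For $n=0$ it is integration, by Lemma 4.4.

Let $n\ge1$. A family $c$ is the sum of its members $c_x$, and $\mathrm{Sum}_n$ preserves sums. The spans $Y\leftarrow\{y\}\to *$, labelled by identities, give a cone $d\to d_y$. By Lemma 2.4 it is a limit cone. Lemma 4.2, applied to opposite categories, shows that $\mathrm{Sum}_n$ preserves it too.

On hom-categories between one-point families, $\mathrm{Sum}_n$ is the counit of $F_{n-1}\dashv U_{n-1}$. Composing with the maps $c_x\to c$ and $d\to d_y$ gives the stated formula. ∎

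Call a symmetric monoidal map $p\colon E\to D$ of $n$-fold Segal spaces a *multiplicative $\mathcal K$-fibration* if it is a $\mathcal K$-fibration and the tensor product induces equivalences $E^r\simeq D^r\times_DE$ for all $r\ge0$.

**Proposition 7.1.** *Let $\mathcal C$ be a commutative algebra in $\mathcal V_n$. A multiplicative $\mathcal K$-fibration $p$ induces a map*
$$p_!\colon\mathrm{Map}^\otimes(E,\mathcal C)\to\mathrm{Map}^\otimes(D,\mathcal C).$$
*These maps satisfy $(pq)_!\simeq p_!q_!$ and commute with base change along symmetric monoidal functors.*

*Proof.* Consider the category whose objects are strings of $k$ composable $\mathcal K$-fibrations and whose morphisms are cartesian transformations. Reversing the fibrations gives a functor from it to $\mathrm{Fun}([k]^{op},\mathcal Q_n)$ [HHLN]. This construction is natural in the category and its class of fibrations, and both sides preserve products. So the functor is symmetric monoidal.

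A string of multiplicative fibrations is a commutative algebra in its source. Hence the span $D\leftarrow E=E$ is a map of commutative algebras in $\mathcal Q_n$, compatibly with composition and base change. Let $\chi_p\colon D\to\mathrm{Fam}_n(E)$ be the adjoint symmetric monoidal map, and set
$$p_!Z=\mathrm{Sum}_n\circ\mathrm{Fam}_n(Z)\circ\chi_p .$$
Base change follows from the corresponding property of $\chi_p$.

For composition, we have $\chi_{pq}\simeq\mu\circ\mathrm{Fam}_n(\chi_q)\circ\chi_p$. By Remark 5.2, $\mathrm{Sum}_n\circ\mu\simeq\mathrm{Sum}_n\circ\mathrm{Fam}_n(\mathrm{Sum}_n)$ as symmetric monoidal functors. Together with the naturality of $\mu$, these give $(pq)_!\simeq p_!q_!$. ∎

**Proof of Theorem C.** The $n$-category $\mathrm{Bord}_n^X$ is the completion of a symmetric monoidal $n$-fold Segal space $\mathrm{PBord}_n^X$ [Lur, CS]. Since $\mathcal C$ is complete, we may work with the latter. Its multisimplices are manifolds $M$ with $X$-structure and a grid of cuts. The fibre of
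$$p\colon\mathrm{PBord}_n^Y\to\mathrm{PBord}_n^X$$
over $M$ is the space $\mathcal F(M)$ of lifts of the $X$-structure to $Y$.

The manifold $M$ has the homotopy type of a finite complex. So $\mathcal F(M)$ is a finite limit of fibres of $f$, and it lies in $\mathcal K$. Active operators forget inner cuts or repeat cuts, and do not change $\mathcal F(M)$. Condition (c) is automatic for a map of $n$-fold Segal spaces. Finally, $\mathcal F$ takes disjoint unions to products.

Thus $p$ is a multiplicative $\mathcal K$-fibration, and we set $f_!=p_!$. The description of the fibres also shows that a pullback of tangential structures gives a pullback of fibrations. So Proposition 7.1 gives Fubini and base change.

A closed $k$-manifold is an object of the $k$-fold endomorphism category $\Omega^k$ of the unit. By Lemma 2.4, $\Omega^k\mathrm{Fam}_n(\mathcal C)\simeq\mathrm{Fam}_{n-k}(\Omega^k\mathcal C)$. Under this equivalence, $\mathrm{Fam}_n(Z)\chi_p(M)$ is the family $\varphi\mapsto Z(M,\varphi)$ on $\mathcal F(M)$, and $\mathrm{Sum}_n$ restricts to $\mathrm{Sum}_{n-k}$. Theorem B gives the stated values, with the colimit formed in $\Omega^k\mathcal C$. ∎

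### 7.2 Examples

**Linear targets.** By construction, $\mathcal V_n$ is a full suboperad of the $n$-fold iterated $\mathcal V_0$-enriched categories. It consists of those with sums at every level.

Let $\mathcal K$ be the $\pi$-finite spaces. Let $\mathcal W$ be an $\infty$-semiadditive presentably symmetric monoidal category. Examples are vector spaces or chain complexes in characteristic zero, and $K(h)$-local or $T(h)$-local spectra [HL, CSY22]. The unit functor $\mathcal V_0\to\mathcal W$ has a lax symmetric monoidal right adjoint. So Theorems B and C apply to every symmetric monoidal $n$-fold $\mathcal W$-enriched category with $\pi$-finite colimits at all levels.

**Minimal targets.** For a commutative algebra $R$ in $\mathcal V_0$, put $R^{(0)}=R$ and $R^{(k)}=\widehat{BR^{(k-1)}}$. Here $B$ denotes the one-object enriched category. Then $R^{(n)}$ is a commutative algebra in $\mathcal V_n$, and $\Omega R^{(n)}\simeq R^{(n-1)}$.

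Take $R=\mathbb C$, the endomorphisms of the unit vector space. Then $\mathbb C^{(1)}$ is the category of finite-dimensional vector spaces, because that category has all sums and is a sum-extension of $B\mathbb C$. Integration in $\mathbb C$ is summation weighted by homotopy cardinality [CSY21].

**Corollary 7.2.** *Let $n\ge1$, let $A$ be a $\pi$-finite space, and let $\omega\in H^n(A;\mathbb C^\times)$. There is a fully extended oriented theory $\mathrm{Bord}_n^{\mathrm{or}}\to\mathbb C^{(n)}$ whose value on a closed $n$-manifold $M$ is*
$$\sum_{[\varphi]\in\pi_0\mathrm{Map}(M,A)}\langle\varphi^*\omega,[M]\rangle\prod_{i\ge1}\big|\pi_i(\mathrm{Map}(M,A),\varphi)\big|^{(-1)^i}.$$

*Proof.* The Thom class and $\omega$ give a map $\Sigma^nMTSO(n)\wedge A_+\to\Sigma^nH\mathbb C^\times$. By [SP], this is an invertible theory with tangential structure $BSO(n)\times A$ and partition function $\langle\varphi^*\omega,[M]\rangle$. Since $\Omega^n\mathbb C^{(n)}=\mathbb C$, the spectrum $\Sigma^nH\mathbb C^\times$ is the $(n-1)$-connected cover of the Picard spectrum of $\mathbb C^{(n)}$. So the theory takes values in $\mathbb C^{(n)}$. Apply Theorem C to $BSO(n)\times A\to BSO(n)$. ∎

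For $A=BG$ with $G$ finite, this is Dijkgraaf–Witten theory. Theorem C does not require the input theory to be invertible. It gauges any $\pi$-finite symmetry of any fully extended theory with such a target. Applied to $BSpin(n)\to BSO(n)$, it sums over spin structures.

**Beyond finite spaces.** Let $\mathcal K$ be the countable homotopy types, and let $\mathrm{Cat}_{\mathcal K}$ be the category of small categories with $\mathcal K$-indexed colimits. The assignment $X\mapsto\mathcal K^X$ is a symmetric monoidal functor $\mathrm{Span}_1\mathcal K\to\mathrm{Cat}_{\mathcal K}$ which sends $X$ to the $X$-indexed colimit of the unit [BM]. It therefore induces a symmetric monoidal left adjoint $\mathcal V_0\to\mathrm{Cat}_{\mathcal K}$.

So, for a commutative algebra $\mathcal R$ in $\mathrm{Cat}_{\mathcal K}$, the space $R=\iota\mathcal R$ is a commutative algebra in $\mathcal V_0$, with integration given by colimits. One example is the category of $\aleph_1$-compact modules over a commutative ring spectrum. For theories valued in $R^{(n)}$, Theorem C gauges the homotopy type of any Lie group $G$. The value of the gauged theory on a closed $n$-manifold $M$ is a twisted homology spectrum of $\mathrm{Map}(M,BG)$.
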